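\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\dbar}{\overline{\partial}}
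\newcommand{\hpi}{\widehat{\pi}}
\newcommand{\rA}{\widehat{A}^{1/2}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Riemann--Roch theorem for deformations of gerbes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemann--Roch theorem for all deformation quantizations of gerbes on smooth and complex manifolds, with no restriction on the Poisson structure or on the class of the gerbe. On a compact K\"ahler manifold it gives a Hodge-theoretic criterion, valid to all orders, for a semiregular complex to admit a quantization, and it determines the action of Fourier--Mukai transforms on deformations of Calabi--Yau manifolds.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove the Riemann--Roch theorem for deformation quantizations of gerbes. P.~Bressler, A.~Gorokhovsky, R.~Nest and B.~Tsygan showed in \cite{BGNT4} that the deformations of a gerbe $\cS$ are classified by the Maurer--Cartan elements $\pi$ of an $L_\infty$-algebra $\fs(\cO)_H$ of multivector fields, twisted by a closed $3$-form $H$ which represents $\cS$. Their index theorem \cite{BGNT3} covers deformations of symplectic type. We express the cyclic homology of an arbitrary deformation, and the Chern characters of its modules, in terms of $\pi$ and $H$.

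Throughout, $X$ is a $C^\infty$ or complex manifold, $\cO$ is its sheaf of complex-valued smooth or holomorphic functions, and $\cS$ is a twisted form of $\cO$. The base ring $R$ is either $\C[[\hbar]]$ or a non-negatively graded Artin algebra with $R_0=\C$. Its maximal ideal is $\m$, and tensor products with $R$ are completed. A \emph{deformation} of $\cS$ is an $R$-algebroid stack $\cA$ which reduces to $\cS$ and is locally given by a bidifferential star product. For $R=\C[[\hbar]]$ and $X$ complex these are the DQ-algebroids of \cite{KS}. We write $\sigma\colon\cA\to\cS$ for the reduction. The correspondence between $\cA$ and $\pi$ is normalized by Kontsevich's formality morphism (see \ref{ss:twist}), which takes the place of the morphism used in \cite{BGNT4}.

The result is easiest to state for a $C^\infty$ manifold. Then $\pi$ is a formal twisted Poisson structure, with Koszul differential $\delta_\pi=[d,\iota_\pi]+\frac12[[H,\iota_\pi],\iota_\pi]$.

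\begin{thm}\label{thm:smooth}
Let $X$ be a $C^\infty$ manifold. There is an isomorphism
\[
T\colon HH_0(\cA)\longrightarrow \bigl(C^\infty(X)\otimes R\bigr)\big/\,\delta_\pi\bigl(\Omega^1(X)\otimes R\bigr)
\]
such that, for every perfect complex $M$ of $\cA$-modules,
\[
T(\ch M)=\sum_{k\geq0}\frac{(-1)^k}{k!}\,\iota_\pi^k\bigl[\widehat A(X)\ch(\sigma M)\bigr]_{2k}.
\]
\end{thm}

Here $\ch(\sigma M)$ is the Chern character in $H$-twisted de Rham cohomology.

To state the general result, let $\Omega^{p,q}$ be the sheaf of smooth $(p,q)$-forms, placed in degree $q-p$. In the $C^\infty$ case all forms have type $(p,0)$. The form $H$ is chosen with $H^{0,3}=0$, and $\pi$ has components in $\Omega^{0,2-p}(\bigwedge^pT)\otimes\m$ for $p=0,1,2$. Let $u$ be a variable of degree $2$. The twisted periodic de Rham complex is
\[
P_H=\Omega((u))\otimes R,\qquad d_H=\dbar+u\partial+H^{1,2}+uH^{2,1}+u^2H^{3,0}.
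\]
The Maurer--Cartan equation for $\pi$ says that the lattice
\[
\Lambda_\pi=\exp(\iota_\pi/u)\bigl(\Omega[[u]]\otimes R\bigr)
\]
is a subcomplex of $P_H$. For a class $\xi$ in the $K$-theory of $\cS$ put
\[
v(\xi)=\rA\ch(\xi),\qquad \rA=\prod_i\Bigl(\frac{x_i/2}{\sinh(x_i/2)}\Bigr)^{1/2},
\]
where the $x_i$ are the Chern roots of the holomorphic, respectively complexified, tangent bundle. In the $C^\infty$ case $\rA$ is the usual class $\widehat A(X)$. Characteristic classes are normalized as in \ref{ss:chern}.

\begin{thm}[Riemann--Roch]\label{thm:RR}
Let $\cA$ be the deformation of $\cS$ which corresponds to $\pi$.
\begin{enumerate}
\item There is an isomorphism $T\colon\widehat{CC}{}^-(\cA)\to\Lambda_\pi$ in the derived category of sheaves of differential graded $R[[u]]$-modules, where $\widehat{CC}{}^-(\cA)$ is the negative cyclic complex of \ref{ss:trace}.
\item Let $Z\subseteq X$ be closed and let $\xi$ be a class in $K_i$ of the category of perfect complexes of $\cA$-modules supported on $Z$. Then the image of $T(\ch\xi)$ in $H^{-i}_Z(X;P_H)$ equals $v(\sigma\xi)$.
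\end{enumerate}
\end{thm}

Suppose now that $X$ is compact K\"ahler and that $\cS$ is \emph{flat}, that is, given by a locally constant cocycle. Every torsion gerbe is of this kind. We may then take $H=0$. Setting $u=1$, let
\[
F^k_\pi\subseteq H^\bullet(X;\C)\otimes R
\]
be the image of $H^{-k}(X;\Lambda_\pi)$. This is the Hodge filtration of the formal generalized complex structure $\pi$ (cf.\ \cite{G}). For $\pi=0$ it is the sum of the $H^{p,q}$ with $p-q\in\{k,k+2,\dots\}$. A complex $M$ is \emph{semiregular} if the map of Buchweitz and Flenner \cite{BF},
\[
\sr\colon\Ext^2(M,M)\to\bigoplus_qH^{q+2}(X;\Omega^q_{\mathrm{hol}}),\qquad o\mapsto\tr\bigl(o\cdot\exp(-\mathrm{At}(M))\bigr),
\]
is injective.

\begin{thm}\label{thm:semireg}
Let $X$ be compact K\"ahler, $\cS$ flat, and $M$ a bounded complex of $\cS$-twisted holomorphic vector bundles. If $M$ is the reduction of a perfect complex of $\cA$-modules, then $v(M)\in F^0_\pi$. If $M$ is semiregular, the converse holds.
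\end{thm}

Line bundles are semiregular. Taking $M=\cO$ decides when a quantization is a sheaf of algebras and not merely a stack.

\begin{cor}\label{cor:sheaf}
Let $X$ be compact K\"ahler and $\cS$ trivial. The trivializing object of $\cS$ lifts to a global object of $\cA$ if and only if $\rA\in F^0_\pi$.
\end{cor}

The first obstruction here involves the contraction of $\pi$ with $\ch_2(T)/24$. In the symplectic case this is the Rozansky--Witten class which appears in \cite{BGNT0}. The corollary accounts for all the higher obstructions.

\begin{thm}\label{thm:FM}
Let $X$ and $Y$ be connected compact K\"ahler manifolds with flat gerbes. Let $\cA_X$, $\cA_Y$ be deformations corresponding to $\pi_X$, $\pi_Y$, and let $K$ be the reduction of a perfect complex of modules over $\cA_X^{\op}\boxtimes\cA_Y$. Put $\Phi(\alpha)=\int_Xv(K)\wedge\alpha$. Then $\Phi(F^k_{\pi_X})\subseteq F^k_{\pi_Y}$ for all $k$.

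Suppose further that $\Phi$ is an isomorphism of the undeformed filtered spaces and that $Y$ has trivial canonical bundle. Then the inclusions are equalities, and they determine $\cA_Y$ up to equivalence.
\end{thm}

The assumption on $\Phi$ holds for kernels of derived equivalences between projective varieties. Arinkin, Block and Pantev \cite{ABP} proved that a Fourier--Mukai equivalence carries deformations to deformations. The resulting map was computed to first order by Toda \cite{To}, and for constant Poisson structures on tori in \cite{BBP}. Theorem \ref{thm:FM} computes it to all orders for Calabi--Yau manifolds.

Several cases of Theorem \ref{thm:RR} were known. The symplectic case is the algebraic index theorem of \cite{F,NT,BNT}, extended to gerbes in \cite{BGNT3}; for recent uses see \cite{BG,MD}. For the trivial gerbe on a $C^\infty$ manifold the theorem is due to Tamarkin and Tsygan \cite{TT}, Dolgushev and Rubtsov \cite{DR}, and Cattaneo, Felder and Willwacher \cite{CFW}. Kashiwara and Schapira \cite{KS} constructed the Hochschild class of a module over any DQ-algebroid. The undeformed Hochschild calculus was determined in \cite{CRV}, and for dg manifolds in \cite{LSX}. The expectation that quantization moves the Hodge filtration by $\exp\iota_\pi$ goes back to Kontsevich (see \cite{KKP}), and has been pursued by A.~Lindberg and B.~Pym. Theorem \ref{thm:semireg} is modelled on the semiregularity theorems of \cite{BF,P,BLM}. Obstructions to quantizing bundles in the symplectic case are studied in \cite{BH}.

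The local input of the proof is the formality theorem for cyclic chains \cite{Sh,W}. The main difficulty is to show that the image of a Chern character does not depend on the deformation parameter. In \cite{CFW} this is done with the Gauss--Manin connection and further configuration space integrals. We instead rescale the deformation by a variable $s$ and apply formality in one dimension more, with $s$ as a Casimir coordinate. The Chern character becomes a closed form on $X\times\mathbb A^1$, and the theorem compares its restrictions to $s=1$ and $s=0$. This follows the idea of Katz and Oda \cite{KO} that horizontal classes come from the total space. The same homotopy, applied to a curved module, proves Theorem \ref{thm:semireg}.

Section \ref{s:formality} collects the local formality results. Section \ref{s:calculus} describes Maurer--Cartan elements as lattices. Section \ref{s:cyclic} constructs $T$, and Section \ref{s:RR} proves Theorems \ref{thm:smooth} and \ref{thm:RR}. The K\"ahler case is treated in Section \ref{s:hodge}. All constructions commute with quotients of $R$. We therefore argue over Artin algebras, and the case $R=\C[[\hbar]]$ is obtained as the derived inverse limit.

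\section{Formality}\label{s:formality}

\subsection{Cochains and chains}
Let $A=\C[[y_1,\dots,y_d]]$. Denote by $V$ the multivector fields, by $D$ the normalized continuous Hochschild cochains, by $C$ the normalized completed Hochschild chains, and by $\widehat\Omega$ the differential forms. Chains of length $m$ and $m$-forms have degree $-m$. The DGLA $D[1]$ acts on the mixed complex $(C,b,B)$ by Lie derivatives $L$. The Lie algebra $V[1]$ acts on $(\widehat\Omega,0,\partial)$ by $L_v=[\partial,\iota_v]$, where $\partial$ is the de Rham differential.

Let $\mathfrak K$ be a commutative dg algebra, concentrated in finitely many non-negative degrees. A Maurer--Cartan element of $(\mathfrak K\otimes D\otimes R)[1]$ is a structure of curved dg algebra on $\mathfrak K\otimes A\otimes R$. It consists of a product $*$, a derivation $\mathsf D$ and a curvature $F$. We fix signs so that $\mathsf D^2=[F,\cdot]$. Koszul signs are suppressed.

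\subsection{The morphisms of Kontsevich and Shoikhet}

\begin{thm}[\cite{K,Sh,D,W}]\label{thm:local}
There are an $L_\infty$ quasi-isomorphism $U\colon V[1]\to D[1]$ and a quasi-isomorphism $S\colon C\to\widehat\Omega$ of $L_\infty$-modules over $V[1]$ with the following properties.
\begin{enumerate}
\item[(a)] $U_1$ and $S_0$ are the Hochschild--Kostant--Rosenberg maps. In particular $S_0(f_0\otimes\dots\otimes f_m)=f_0\,\partial f_1\cdots\partial f_m/m!$.
\item[(b)] $U$ and $S$ are $GL_d$-equivariant. The maps $U_n$ for $n\geq2$ and $S_n$ for $n\geq1$ vanish when one of the multivectors is a linear vector field or a constant function. For $n\geq2$ the map $U_n$ vanishes on $n$ vector fields.
\item[(c)] Every $S_n$ intertwines $B$ with $\partial$.
\end{enumerate}
\end{thm}

We also need the form of these maps. Each is a sum over graphs without loops or multiple edges. The $n$ interior vertices carry multivectors, a $p$-vector having $p$ outgoing edges. The boundary vertices carry functions. An edge with index $i$ applies $\partial/\partial y_i$ to its target. The weight of a graph does not depend on $d$. It is the integral of a product of angle forms, one for each edge, over a configuration space.

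For $U$ the configurations lie in the upper half-plane and are taken modulo $z\mapsto az+b$. For $S$ they lie in the disc with $f_0$ placed at $1$, so a chain of length $m$ gives a space of dimension $2n+m$. There is then an extra vertex at the centre, which receives no edges. An edge with index $i$ leaving the centre contributes the factor $\partial y_i$, and its angle form is the normalized differential of the argument of its target.

Let $\gamma=\gamma_0+\gamma_1+\gamma_2$ with $\gamma_p\in\mathfrak K^{2-p}\otimes V^p\otimes R$ and $\gamma_2\equiv0$ modulo $\m$. Put
\[
U(\gamma)=\sum_{n\geq1}\frac1{n!}U_n(\gamma,\dots,\gamma),\qquad
S^\gamma=\sum_{n\geq0}\frac1{n!}S_n(\gamma,\dots,\gamma;\,\cdot\,).
\]
The sums are finite. If $\gamma$ is a Maurer--Cartan element, so is $U(\gamma)$, and $S^\gamma$ is a morphism of mixed complexes
\begin{equation}\label{eq:Sgamma}
\bigl(\mathfrak K\otimes C\otimes R,\ d_{\mathfrak K}+b+L_{U(\gamma)},\ B\bigr)\longrightarrow
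\bigl(\mathfrak K\otimes\widehat\Omega\otimes R,\ d_{\mathfrak K}+L_\gamma,\ \partial\bigr).
\end{equation}

\subsection{Vector fields and functions}

\begin{lemma}\label{lem:wheels}
Let $\tau=\Gamma+\omega$ with $\Gamma\in\mathfrak K^1\otimes V^1$ and $\omega\in\mathfrak K^2\otimes V^0$. Let $\Xi$ be the matrix with entries $\partial(\partial\Gamma^i/\partial y_j)$. Then $U(\tau)=\tau$ and
\[
S^\tau=W\wedge S_0,\qquad W={\det}^{1/2}\frac{\Xi/2}{\sinh(\Xi/2)}.
\]
\end{lemma}

\begin{proof}
On $k$ vector fields and $r$ functions, $U_{k+r}$ takes values in cochains of arity $2-k-2r$. Together with (b) this gives $U(\tau)=\tau$.

A graph contributing to $S_{k+r}$ on these arguments has $2k+2r+m$ edges, of which $k$ leave interior vertices. At most $k+r+m$ edges leave the centre, because an edge from the centre to $f_0$ carries the zero form. Hence $r=0$, and the centre is joined to every vertex except $f_0$.

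Call an interior vertex a leaf if it receives no further edge. Let $I$ be a nonempty set of interior vertices, and consider the sum of the graphs in which all elements of $I$ are leaves. At $y=0$ this sum is the value of $S_k$ when the fields at $I$ are replaced by their linear parts. It vanishes by (b). Having constant coefficients, it vanishes identically. By inclusion and exclusion, only graphs without leaves remain.

In such a graph the $k$ edges leaving the interior vertices permute these vertices. The graph is thus a union of wheels, with spokes from the centre, and of edges from the centre to $f_1,\dots,f_m$. Its weight is the product of the weights of the wheels and of the volume $1/m!$ of the simplex of boundary points. Therefore $S^\tau=\exp(\sum c_k\tr\Xi^k)\wedge S_0$ for universal constants $c_k$, and $\omega$ plays no role. For $\omega=0$ the factor is computed in \cite{CRV} (see also \cite{CFW}), and it equals $W$.
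\end{proof}

\subsection{An extra variable}
Let $\gamma(s)$ depend polynomially on a variable $s$. Regard it as a multivector in the $d+1$ variables $y,s$ which does not involve $\partial/\partial s$. Write $\widetilde U$, $\widetilde S$ for the morphisms in $d+1$ variables. Chains in $d+1$ variables are \emph{not} linear over $\C[s]$. For $c\in\C$, let $\ev_c$ be the substitution $s=c$, $ds=0$.

\begin{lemma}\label{lem:casimir}
The cochain $\widetilde U(\gamma(s))$ is the $\C[s]$-multilinear extension of $U(\gamma(s))$, and
$\ev_c\circ\widetilde S^{\gamma(s)}=S^{\gamma(c)}\circ\ev_c$.
\end{lemma}

\begin{proof}
Only an edge leaving the centre can carry the index of $s$, and such an edge contributes the factor $ds$. All other terms are those of the formulas in $d$ variables.
\end{proof}

\subsection{Opposites and products}
The next lemma is used only for Theorem \ref{thm:FM}. Put $\gamma^\dagger=-\gamma_0+\gamma_1-\gamma_2$.

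\begin{lemma}\label{lem:sym}
If $U(\gamma)$ is the structure $(*,\mathsf D,F)$, then $U(\gamma^\dagger)$ is $(*^{\op},\mathsf D,-F)$. If $\gamma'$ and $\gamma''$ involve disjoint sets of variables, then $U(\gamma'+\gamma'')$ is the tensor product of the curved algebras $U(\gamma')$ and $U(\gamma'')$.
\end{lemma}

\begin{proof}
The reflection $z\mapsto-\bar z$ reverses the order of the $m$ boundary points and multiplies the weight by $(-1)^{n+1+m(m-1)/2}$. Passing to $\gamma^\dagger$ multiplies the contribution of a graph by $(-1)^{n+m}$. The product of these signs is $+1$ for $m=1,2$ and $-1$ for $m=0$.

For $\gamma'+\gamma''$ no edge joins vertices of different kinds. If $m=2$, we fix the boundary points, and the weight is the product of the weights of the two parts. If $m\leq1$ and both parts are nonempty, the integrand is basic for dilations of one part alone, so the weight is zero.
\end{proof}

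\section{Calculus in the presence of a $3$-form}\label{s:calculus}

\subsection{Jets}\label{ss:jets}
Let $\cJ$ be the sheaf of smooth sections of the bundle of infinite jets of $\cO$, with its flat connection $\nabla$. Using a partition of unity, identify $\cJ$ with the completed symmetric algebra of the cotangent bundle. A smooth frame then identifies $\cJ$ with $C^\infty[[y]]$ and $\nabla$ with $d+\Gamma$, where $\Gamma$ is a $1$-form with values in formal vector fields. A change of frame acts by a linear substitution and adds to $\Gamma$ a form with values in linear vector fields.

We use three sheaves of bigraded algebras with differentials $\partial$, $\dbar$, which we call \emph{models}:
\[
\cK_X^{p,q}=\Omega^{p,q},\qquad
\cK_\cJ^{p,q}=\Omega^q\otimes\widehat\Omega^p(\cJ),\qquad
\cK_\infty^{p,q}=\bigoplus_{a+b=q}\Omega^a\otimes\mathrm{Jets}(\Omega^{p,b}).
\]
In the last two, $\partial$ acts on the jet factor. The differential $\dbar$ is $\nabla$ for $\cK_\cJ$, and it is the sum of $\nabla$ and the Dolbeault operator on jets for $\cK_\infty$. We put $\cK^{p,q}$ in degree $q-p$.

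Each model has a sheaf $\cV$ of multivector fields with coefficients in $\cK^{0,\bullet}$, which acts by $\iota_v$ and $L_v=[\partial,\iota_v]$. The natural maps
\begin{equation}\label{eq:models}
\cK_X\xrightarrow{\ j^\infty\ }\cK_\infty\longleftarrow\cK_\cJ,
\end{equation}
and the corresponding maps of the sheaves $\cV$, are quasi-isomorphisms of fine complexes with respect to $\dbar$; see \cite[\S5.5]{BGNT4}.

\subsection{Lattices}
Fix a model $\cK$, and let $F^1\cK$ be its part with $p\geq1$. For $c\in F^1\cK$ write $c_u=\sum_pu^{p-1}c^{p,\bullet}$. Given a global closed $3$-form $h\in F^1\cK$, put
\[
P_h=\cK((u))\otimes R,\qquad d_h=\dbar+u\partial+h_u,\qquad \Lambda_0=\cK[[u]]\otimes R.
\]

Let $\cW$ be the sheaf of $\C[u]$-algebras of operators generated by $\iota_v$ and $uL_v$ for $v\in\cV$, and by the multiplications by $u\alpha$ for $\alpha\in\cK^{1,0}$. By Cartan's formulas, $[\cW,\cW]\subseteq u\cW$ and $[d_h,\cW]\subseteq\cW$. Hence $\fl=u^{-1}\cW$ is a sheaf of DGLA. It is the direct sum of the abelian subalgebra $\mathfrak a=u^{-1}\iota(\cV)$ and the dg subalgebra $\mathfrak p$ of operators without a pole at $u=0$.

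The polar parts of the iterated commutators $[\dots[d_h,\iota_{v_1}/u],\dots,\iota_{v_n}/u]$ define an $L_\infty$-structure on $\Gamma(X;\cV)[1]$, by \cite{V}. We denote this algebra by $\fs(\cK)_h$. Its brackets are $\dbar$ and the Schouten bracket, corrected by contractions with $h^{1,2}$, $h^{2,1}$ and $h^{3,0}$. Thus $\fs(\cK_X)_H$ is the algebra $\fs(\cO)_H$ of \cite[\S5.4]{BGNT4}, up to the sign convention for $H$.

For $\pi\in\Gamma(X;\cV^2)\otimes\m$ put $\Lambda_\pi=\exp(\iota_\pi/u)\Lambda_0$. We call these submodules \emph{lattices}. The description below is in the spirit of \cite{FM}.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item $\Lambda_\pi$ is a subcomplex of $P_h$ if and only if $\pi$ is a Maurer--Cartan element of $\fs(\cK)_h\otimes\m$.
\item Maurer--Cartan elements $\pi$, $\pi'$ are gauge equivalent if and only if $\Lambda_{\pi'}=\exp([d_h,x])\Lambda_\pi$ for some global $x\in\fl^{-1}\otimes\m$.
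\item For a global $2$-form $c\in F^1\cK$, the isomorphism $\exp(c_u)\colon P_{h+dc}\to P_h$ carries lattices to lattices and induces a bijection on gauge equivalence classes.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $d_\pi=\exp(-\iota_\pi/u)\,d_h\exp(\iota_\pi/u)$ lies in $d_h+\fl\otimes\m$. By the definition of the brackets, its polar part is $u^{-1}$ times the contraction with the Maurer--Cartan expression of $\pi$. This proves (1).

By nilpotence, $\exp(\fl^0\otimes\m)=\exp(\mathfrak a^0\otimes\m)\exp(\mathfrak p^0\otimes\m)$. So the lattices form the orbit of $\Lambda_0$ under this group, and $\Lambda_\pi$ determines $\pi$. The operators $[d_h,x]$ form a Lie subalgebra. To compute its infinitesimal action at $\Lambda_\pi$, write
\[
x=\iota_v/u+\Ad(\exp(\iota_\pi/u))\,x',\qquad x'\in\mathfrak p\otimes\m .
\]
The second term preserves $\Lambda_\pi$, because $[d_\pi,x']$ has no pole. The first moves $\pi$ by the polar part of $[d_\pi,\iota_v/u]$, which is the infinitesimal gauge action of $v$. The two actions therefore have the same orbits, which is (2).

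Finally, $c_u$ is a nilpotent element of $\mathfrak p$. Hence $\exp(c_u)$ normalizes $\fl$ and preserves $\Lambda_0$. It also intertwines $d_{h+dc}$ with $d_h$. Now (3) follows from (1) and (2).
\end{proof}

\subsection{Comparison of the models}\label{ss:compare}
Let $h\in F^1\cK_\cJ$ be a closed $3$-form. By \eqref{eq:models} there are a closed form $H\in F^1\cK_X$ and a $2$-form $c\in F^1\cK_\infty$ with $j^\infty H=h+dc$. Fix them. The maps \eqref{eq:models} and $\exp(-c_u)$ give an isomorphism
\[
\kappa\colon P_h(\cK_\cJ)\longrightarrow P_H(\cK_X)
\]
in the derived category. It is defined over $\C$ and commutes with multiplication by untwisted de Rham classes.

\begin{prop}\label{prop:compare}
There is a bijection $\hpi\leftrightarrow\pi$ between the gauge classes of Maurer--Cartan elements of $\fs(\cK_\cJ)_h\otimes\m$ and of $\fs(\cK_X)_H\otimes\m$. For corresponding elements there is an isomorphism $\Lambda_{\hpi}\to\Lambda_\pi$ in the derived category which is compatible with $\kappa$.
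\end{prop}

\begin{proof}
The maps \eqref{eq:models} induce strict morphisms of $L_\infty$-algebras and morphisms of lattices. Filtering by powers of $\m$ and $u$, and by $p$, shows that all of them are quasi-isomorphisms. It remains to apply Lemma \ref{lem:lattice}(3) in $\cK_\infty$. The gauge equivalences which intervene act by the operators $\exp([d_h,x])$, and these are homotopic to the identity of $P_h$.
\end{proof}

\section{Formality for the algebroid cyclic complex}\label{s:cyclic}

\subsection{Presentations of gerbes}\label{ss:present}
The complex
\[
\cJ^\times\xrightarrow{\ \nabla\log\ }\Omega^1\otimes\cJ\longrightarrow\Omega^2\otimes\cJ\longrightarrow\cdots
\]
is a resolution of $\cO^\times$. Its quotient by the subcomplex $(C^\infty)^\times\to\Omega^1\to\cdots$ consists of fine sheaves. So the class of $\cS$ is represented, on some cover $\{U_i\}$, by a cocycle of the form
\[
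(g_{ijk},\ \alpha_{ij},\ \beta_i-\omega).
\]
Here $(g,\alpha,\beta)$ is a smooth gerbe with connection and curving, and $\omega$ is a global section of $\Omega^2\otimes\cJ$ with $\nabla\omega=d\beta_i$.

Put $h=\partial\omega\in\cK_\cJ^{1,2}$. This form is closed, and we choose $H$ and $c$ as in \ref{ss:compare}. This is the form $H$ of \cite[\S6.2]{BGNT4}. The algebra $\fs(\cK_\cJ)_h$ is a DGLA with differential $\nabla+[\omega,\cdot]$. If $\cS$ is flat, we take $g$ locally constant and all of $\alpha,\beta,\omega,H,c$ equal to zero.

\subsection{Deformations as categories of connections}
Let $\mathfrak g_\omega$ be the DGLA of global sections of $(\Omega\otimes D(\cJ))[1]$, with the Hochschild differential twisted by $\nabla+[\omega,\cdot]$. A Maurer--Cartan element $\Pi=\Pi_0+\Pi_1+\Pi_2$ of $\mathfrak g_\omega\otimes\m$ gives $\cB=\Omega\otimes\cJ\otimes R$ a product $*$, a derivation $\mathsf D=\nabla+\Pi_1$, and an element $F=\omega+\Pi_0$. Over $U_i$, the triple $(\cB,\mathsf D,F-\beta_i)$ is a curved dg algebra.

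A \emph{twisted connection} consists of two pieces of data:
\begin{itemize}
\item a bounded graded smooth vector bundle $E$, twisted by $g$;
\item for each local frame of $E$ over an open subset of some $U_i$, an element $a\in\End(E)\otimes\cB$ of total degree one.
\end{itemize}
The element $a$ is required to transform as a connection form under changes of frame, and to be shifted by $\alpha_{ij}$ when $i$ is replaced by $j$. The curvature
\[
o(a)=F-\beta_i+\mathsf Da+a*a
\]
is then a global section of $\End(E)\otimes\cB$.

Twisted connections form a presheaf $\cD$ of curved dg categories. The morphisms are the sections of $\Hom(E,E')\otimes\cB$, with differential $f\mapsto\mathsf Df+a'*f\mp f*a$. Let $\cA_\Pi$ be the stack associated with the flat connections of rank one, concentrated in degree zero, and their closed morphisms of degree zero. For $R=\C$ it is the gerbe of the cocycle in \ref{ss:present}, which we identify with $\cS$.

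\begin{prop}[\cite{BGNT1}; \cite{BGNT4}, \S6.4]\label{prop:stack}
The assignment $\Pi\mapsto\cA_\Pi$ is a bijection from gauge classes to equivalence classes of deformations of $\cS$.
\end{prop}

\begin{proof}
Since the cited theorem is phrased differently, we recall the argument in the present terms. A gauge transformation acts by an isomorphism of the algebras $\cB$ followed by a shift of $a$. A $2$-morphism acts by conjugation with a unit. We obtain a morphism from the Deligne $2$-groupoid to the $2$-groupoid of deformations, compatible with restriction to open sets. Both sides satisfy descent, the first because it comes from a fine sheaf of DGLA. So it suffices to consider a small ball on which $\cS$ is trivial.

There $\mathfrak g_\omega$ is isomorphic to the de Rham complex of jets of multidifferential operators. Hence $\Pi$ may be replaced by the jet of a star product. In that case $a=0$ is flat, and its endomorphisms form the star algebra. Every flat connection of rank one is locally isomorphic to it, because $\Omega\otimes\cJ$ resolves $\cO$. The morphism is thus the tautological equivalence for star products.
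\end{proof}

\subsection{The trace map}\label{ss:trace}
Let $C(\cA)$ be the sheaf associated with the normalized mixed complex of the $R$-linear categories $\cA(U)$. Let $C(\cA/\C)$ be its analogue with tensor products over $\C$. In $C(\cA)$, replace each tensor product of $m+1$ sheaves of morphisms by the formal completion of their exterior product along the diagonal of $X^{m+1}$. Composition is bidifferential, so this gives a mixed complex $\widehat C(\cA)$. We have maps
\[
C(\cA/\C)\to C(\cA)\to\widehat C(\cA).
\]
Put $\widehat{CC}{}^-(\cA)=(\widehat C(\cA)[[u]],\,b+uB)$, with the limit in $u$ understood in the derived sense, and $HH_0(\cA)=H^0(X;\widehat C(\cA))$.

Let $C(\cB)=\Omega\otimes C(\cJ)\otimes R$ be the completed normalized mixed complex of $\cB$ over $\Omega\otimes R$. Its differential is $\nabla+b+L_\omega+L_\Pi$. For a cyclically composable sequence of morphisms in $\cD$ define, in local frames,
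\begin{equation}\label{eq:phi}
\varphi(f_0\otimes\dots\otimes f_m)=\sum_{k_0,\dots,k_m\geq0}\pm\tr\bigl(f_0\otimes a_0^{\otimes k_0}\otimes f_1\otimes\dots\otimes f_m\otimes a_m^{\otimes k_m}\bigr).
\end{equation}
Here $a_j$ is the connection on the object between $f_j$ and $f_{j+1}$, and $\tr$ is the generalized supertrace. This is the map induced by a change of connection, with the signs of \cite{PP}, followed by the trace.

The sum is finite. Indeed, the degrees of forms are bounded, a component of $a$ of form degree $j$ has degree $1-j$ in $\End(E)$, and the trace vanishes unless the degrees in $\End(E)$ add up to zero.

\begin{lemma}\label{lem:phi}
Formula \eqref{eq:phi} defines a morphism of mixed complexes $\varphi\colon C(\cD)\to C(\cB)$. Its restriction to $C(\cA)$ extends to $\widehat C(\cA)$. For $R=\C$ the map $S_0\varphi\colon\widehat C(\cS)\to(\cK_\cJ,\dbar+h)$ is a quasi-isomorphism.
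\end{lemma}

\begin{proof}
A scalar form in any slot but the first gives zero in $C(\cB)$. So \eqref{eq:phi} is independent of the frames and of $i$, and $\beta_i$ does not enter the differential. Compatibility with the Hochschild differential is the functoriality of \cite{PP}. Both $B\varphi$ and $\varphi B$ are the sum over all ways of cutting the cyclic word in \eqref{eq:phi} and placing $1$ in front. The formula is continuous for the adic topology, so it extends to $\widehat C(\cA)$.

The last assertion is local. Choose an object of $\cS$, with connection $a$. All objects are locally isomorphic to it, so $\widehat C(\cO)\to\widehat C(\cS)$ is a quasi-isomorphism. On $\widehat C(\cO)$ the map $S_0\varphi$ is the composition of the Hochschild--Kostant--Rosenberg map, the map $j^\infty$, and multiplication by $\exp(\pm\partial a)$. The first two are quasi-isomorphisms, and the third is an isomorphism.
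\end{proof}

\subsection{Formality with a twist}\label{ss:twist}
Let $\hpi$ be a Maurer--Cartan element of $\fs(\cK_\cJ)_h\otimes\m$. In a frame over $U_i$ put $\tau=\Gamma+\omega-\beta_i$. Then $\tau$ and $\tau+\hpi$ are Maurer--Cartan elements with coefficients in $\mathfrak K=\Omega$. By Lemma \ref{lem:wheels},
\[
U(\tau+\hpi)=\tau+\Pi,\qquad\Pi\equiv0\pmod\m .
\]
By Theorem \ref{thm:local}(b), neither $\Pi$ nor $S^{\tau+\hpi}$ depends on the frame or on $i$.

For the same reason the twist of $U$ by $\tau$ is a globally defined $L_\infty$-morphism $\fs(\cK_\cJ)_h\to\mathfrak g_\omega$. The filtration by the degree of forms shows that it is a quasi-isomorphism. So $\hpi\mapsto\Pi$ is a bijection on gauge classes. Together with Propositions \ref{prop:compare} and \ref{prop:stack}, it gives the correspondence $\pi\leftrightarrow\cA=\cA_\Pi$ used in the introduction.

\begin{thm}\label{thm:Psi}
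The map
\[
\Psi=\exp(\iota_{\hpi}/u)\circ S^{\tau+\hpi}\circ\varphi
\]
is a morphism of complexes $C(\cD)[[u]]\to\Lambda_{\hpi}$. It induces a quasi-isomorphism $\widehat{CC}{}^-(\cA)\to\Lambda_{\hpi}$. For $\hpi=0$ it equals $W\wedge S_0\varphi$, and $W$ represents $\rA$.
\end{thm}

\begin{proof}
By \eqref{eq:Sgamma} and Lemma \ref{lem:phi}, the map $S^{\tau+\hpi}\varphi$ intertwines the cyclic differential with $d_h+L_{\hpi}$. Since $h$ has type $(1,2)$, Cartan's formulas and the Maurer--Cartan equation give
\[
\exp(-\iota_{\hpi}/u)\,d_h\exp(\iota_{\hpi}/u)=d_h+L_{\hpi}.
\]
So $\Psi$ is a morphism of complexes. Its value for $\hpi=0$ is given by Lemma \ref{lem:wheels}.

The sheaf of derivations of $\cJ$ carries the flat connection $\nabla$. It also carries the connection $\partial$ along the jet directions for which the fields $\partial/\partial y_i$ are horizontal. The curvature of $\nabla+\partial$ is $\pm\Xi$. Hence $W$ is closed under $\nabla$ and $\partial$, and it is a Chern--Weil form of $\rA$ in the model $\cK_\cJ$. As $W$ is invertible, Lemma \ref{lem:phi} shows that $S^{\tau+\hpi}\varphi$ is a quasi-isomorphism on $\widehat C(\cA)$ modulo $\m$. The theorem follows by filtering by powers of $\m$ and $u$.
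\end{proof}

Let $T$ be the composition of $\Psi$ with the isomorphism of Proposition \ref{prop:compare}. This proves Theorem \ref{thm:RR}(1).

\section{The Riemann--Roch theorem}\label{s:RR}

\subsection{Chern characters}\label{ss:chern}
The Chern character is a natural map from the $K$-theory of a $\C$-linear dg category to its negative cyclic homology over $\C$. Perfect complexes of $\cA$-modules are locally built from the objects of $\cA$. So, by Morita invariance \cite{Ke}, the sheafification of their mixed complex is quasi-isomorphic to $C(\cA/\C)$. A class $\xi$ supported on $Z$ therefore has a character
\[
\ch\xi\in H^{-i}\bigl(R\Gamma_Z(X;C(\cA/\C))[[u]]\bigr),
\]
and $\ch$ commutes with $\C$-linear functors (cf.\ \cite{BGNT2}). We use the same symbol for its image in the homology of $\widehat{CC}{}^-(\cA)$.

For $R=\C$, the \emph{twisted Chern character} is the image of this class under $\kappa S_0\varphi$. It has the expected description by forms. The jets of a bounded complex $M$ of twisted vector bundles form a flat twisted connection $(E,a)$, in which $a$ combines the canonical connection and the differential of $M$. The class $\ch M$ is represented by the identity of $(E,a)$, and
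\[
S_0\varphi(1)=\tr\exp(\pm\partial a).
\]
The form $\partial a$ is the curvature of the superconnection $\nabla+\partial+a$, up to the scalar curving. So this is the usual Chern--Weil form. Accordingly, all characteristic classes are normalized by Chern--Weil theory without factors of $2\pi i$.

\subsection{The scaling homotopy}
Let $\rho\colon R\to R[s]$ be the homomorphism which multiplies $R_j$ by $s^j$. Put $\hpi(s)=\rho(\hpi)$. This is a Maurer--Cartan element with $\hpi(1)=\hpi$ and $\hpi(0)=0$. Regard it as a multivector on $\cJ[s]$.

By Lemma \ref{lem:casimir}, the corresponding structure on $\cB[s]$ is $\rho(\Pi)$. Let $\widetilde\cD$ be its category of twisted connections. We form $C(\widetilde\cD)$ with tensor products over $R\subset R[s]$, and \emph{not} over $R[s]$. Evaluation gives $R$-linear functors $\ev_1$ to $\cD$, and $\ev_0$ to the category of twisted connections for the trivial deformation $\cS\otimes R$.

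\begin{prop}\label{prop:homotopy}
The morphisms of presheaves of complexes
\[
\Psi\circ\ev_1,\quad (W\wedge S_0\varphi)\circ\ev_0\colon\quad C(\widetilde\cD)((u))\longrightarrow P_h
\]
are homotopic.
\end{prop}

\begin{proof}
Carry out the construction of Theorem \ref{thm:Psi} in the $d+1$ variables $y,s$. The frames act only on $y$, so the resulting map
\[
\widetilde\Psi=\exp(\iota_{\hpi(s)}/u)\circ\widetilde S^{\tau+\hpi(s)}\circ\varphi
\]
is globally defined. It is a morphism of complexes from $C(\widetilde\cD)((u))$ to $P_h[s,ds]$. The differential of the target is $d_h+u\,ds\,\partial/\partial s$, because the de Rham differential in $d+1$ variables includes the direction of $s$. The element $\hpi$ does not appear in this differential.

By Lemma \ref{lem:casimir} we have $\ev_1\widetilde\Psi=\Psi\ev_1$. By Lemmas \ref{lem:casimir} and \ref{lem:wheels} we have $\ev_0\widetilde\Psi=(W\wedge S_0\varphi)\ev_0$. The required homotopy is $u^{-1}\int_{s=0}^1\widetilde\Psi$.
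\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RR}(2)]
Applying $\rho$ to connections and morphisms gives a functor $\cD\to\widetilde\cD$. It is not $R$-linear, but it is $\C$-linear, and so it defines a morphism $C(\cA/\C)\to C(\widetilde\cD)$. The composition $\ev_1\rho$ is the identity. The composition $\ev_0\rho$ is $\sigma$ followed by extension of scalars to $R$.

By Proposition \ref{prop:homotopy}, the maps $\Psi$ and $(W\wedge S_0\varphi)\circ\sigma$ from $C(\cA/\C)((u))$ to $P_h$ are homotopic. These maps and the homotopy are given by maps of sheaves with bounded powers of $u^{-1}$, so they pass to cohomology with supports in $Z$. Evaluate on $\ch\xi$, and use $\sigma(\ch\xi)=\ch(\sigma\xi)$. Applying $\kappa$ gives $\rA\ch(\sigma\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Conjugation by $\exp(\iota_\pi/u)$ identifies $\Lambda_\pi$ with $\Omega[[u]]\otimes R$, with a differential congruent to $\delta_\pi$ modulo $u$. Reducing Theorem \ref{thm:RR}(1) modulo $u$ gives the isomorphism $T$.

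In the $C^\infty$ case, elements of $\Omega((u))$ of degree $0$ or $-1$ contain no negative powers of $u$. The projection to the coefficient of $u^0$, taken modulo $\delta_\pi\Omega^1$, is therefore well defined on $H^0$ of the periodic complex. Apply this projection to $\exp(-\iota_\pi/u)\,v(\sigma M)$ and use Theorem \ref{thm:RR}(2).
\end{proof}

\section{Hodge theory of deformations}\label{s:hodge}

In this section the manifolds are compact K\"ahler, the gerbes are flat, and $H=0$. We write $P$ and $\Lambda_\pi$ for the complexes of global sections. By Proposition \ref{prop:compare} we may compute in either model.

\subsection{Degeneration}
Put $Q_R=P/\Lambda_\pi$. A class lies in the filtration $F_\pi$ if and only if its image in $H(Q_R)$ is zero. An ideal $I\subseteq\m$ is called \emph{small} if it is homogeneous and $\m I=0$.

\begin{lemma}\label{lem:degen}
The module $F^k_\pi$ is a direct summand of $H^\bullet(X;\C)\otimes R$ which reduces to the undeformed filtration. For a small ideal $I$, the map
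\[
u^{-1}\colon H^\bullet(\Omega(X),\dbar)\otimes I\longrightarrow H^{\bullet-2}(Q_R)
\]
is injective.
\end{lemma}

\begin{proof}
For $R=\C$, the degeneration of the Hodge spectral sequence shows that $H(P)\to H(Q_\C)$ is onto and that $u^{-1}H(\Omega(X),\dbar)$ injects into $H(Q_\C)$. In general, consider the exact sequence
\[
0\to Q_\C\otimes I\to Q_R\to Q_{R/I}\to0 .
\]
By induction on the length, $H(P)$ maps onto $H(Q_{R/I})$. Hence the connecting homomorphisms vanish. It follows that $H(Q_\C)\otimes I$ injects into $H(Q_R)$ and that $H(P)$ maps onto $H(Q_R)$.

In each degree, $H(Q_R)$ is then generated by lifts of a basis of $H(Q_\C)$, and its length is that of the free module on these lifts. So it is free. The kernel of $H(P)\to H(Q_R)$ is therefore a direct summand with the stated reduction.
\end{proof}

\subsection{Quantization of complexes}
Let $(E,a_0)$ be the flat twisted connection of a bounded complex $M$ of twisted vector bundles. Its endomorphism complex computes $\Ext^\bullet(M,M)$, and $\pm\partial a_0$ represents the Atiyah class. Up to a sign in each degree, the semiregularity map is therefore
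\[
o\longmapsto S_0\varphi(o)=\tr\bigl(o\cdot\exp(\pm\partial a_0)\bigr).
\]

Let $I$ be a small ideal, and let $a$ be a twisted connection over $R$ which lifts $a_0$ and is flat modulo $I$. Its curvature $o=o(a)$ has coefficients in $I$. By the Bianchi identity it defines a class in $\Ext^2(M,M)\otimes I$. This class vanishes if and only if $a$ can be made flat by a correction with coefficients in $I$.

\begin{prop}\label{prop:obstruction}
The image of $v(M)$ in $H^0(Q_R)$ is the class of $\pm u^{-1}\,W\wedge S_0\varphi(o)$.
\end{prop}

\begin{proof}
Consider the object $(E,\rho(a))$ of $\widetilde\cD$, which has curvature $\rho(o)$. The differential of the chain $1$ is $\pm1\otimes\rho(o)=\pm B\rho(o)$. The Hochschild differential of the chain $\rho(o)$ is zero. Indeed, its covariant derivative vanishes by the Bianchi identity, and $\rho(o)\otimes\rho(o)=0$ because $I^2=0$ and chains are $R$-linear. So, for one choice of sign,
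\[
z=1\pm u^{-1}\rho(o)
\]
is a cycle in $C(\widetilde\cD)((u))$.

The chain $\ev_0z$ is the identity of $(E,a_0)$. By Proposition \ref{prop:homotopy}, the class $v(M)$ is therefore represented by $\Psi(1)\pm u^{-1}\Psi(o)$. The first term lies in $\Lambda_{\hpi}$. Since $\m I=0$, the second may be computed modulo $\m$, where $\Psi=W\wedge S_0\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semireg}]
The first assertion is Theorem \ref{thm:RR}(2) with $Z=X$ and $i=0$.

For the converse, suppose that $v(M)\in F^0_\pi$ and that $M$ is semiregular. The condition on $v(M)$ passes to quotients of $R$. Suppose that a flat lift of $a_0$ has been found modulo a small ideal $I$, and extend it arbitrarily to $R$. By Proposition \ref{prop:obstruction} and Lemma \ref{lem:degen}, the Dolbeault class of $W\wedge S_0\varphi(o)$ is zero. Since $W$ is invertible and $M$ is semiregular, the class of $o$ is zero. So the lift can be made flat without changing it modulo $I$. By induction we obtain a flat connection $(E,a)$ over $R$. For $R=\C[[\hbar]]$ the successive lifts converge.

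The functor $x\mapsto\Hom_\cD(x,(E,a))$ is a complex of $\cA$-modules, flat over $R$, whose reduction is a resolution of $M$. To see that it is perfect, restrict to a small ball. There we may assume that $\cA$ is given by a star algebra $\cO_*\subset\cB$ and that $M$ is a complex of free modules. The inclusion of $\End(E)\otimes\cO_*$ into $\End(E)\otimes\cB$ is a quasi-isomorphism, and it remains one modulo $\m$ after twisting by the differential of $M$. Hence $a$ is gauge equivalent to a differential on the free graded module $E\otimes\cO_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sheaf}]
The first component of $\sr$ for $M=\cO$ is the identity of $H^2(X;\cO)$, so $\cO$ is semiregular. A perfect complex which reduces to $\cO$ is a locally free module of rank one, that is, a global object of $\cA$. Now apply Theorem \ref{thm:semireg} with $v(\cO)=\rA$.
\end{proof}

\subsection{Fourier--Mukai transforms}

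\begin{lemma}\label{lem:torelli}
Let $Y$ be connected of dimension $n$, with trivial canonical bundle. If $F^n_\pi=F^n_{\pi'}$, then $\pi$ and $\pi'$ are gauge equivalent.
\end{lemma}

\begin{proof}
Gauge equivalences do not change the filtration, by Lemma \ref{lem:lattice}(2). So, by induction, we may assume that $\pi'=\pi+\eta$, where $\eta$ has coefficients in a small ideal. Then $\dbar\eta=0$.

Let $\nu$ be a holomorphic volume form. By Lemma \ref{lem:degen} there is a cycle $\exp(\iota_\pi/u)\alpha\in\Lambda_\pi$ of degree $-n$ which reduces to $\nu$. It equals
\[
\exp(\iota_{\pi'}/u)\,\alpha-u^{-1}\iota_\eta\nu .
\]
Its class lies in $F^n_{\pi'}$, so $u^{-1}\iota_\eta\nu$ is zero in $H(P/\Lambda_{\pi'})$. By Lemma \ref{lem:degen}, the form $\iota_\eta\nu$ is $\dbar$-exact. Contraction with $\nu$ is an isomorphism of Dolbeault complexes, so $\eta$ is $\dbar$-exact. Its primitive gives the gauge equivalence.
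\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FM}]
The maps \eqref{eq:models} commute with $\dagger$ and with pull-back to a product. Hence, by Lemma \ref{lem:sym}, the deformation $\cA_X^{\op}\boxtimes\cA_Y$ corresponds to $\pi_X^\dagger+\pi_Y$. Set $u=1$. By Theorem \ref{thm:RR}, the class $v(K)$ is represented by a closed form
\[
\exp(\iota_{\pi_X^\dagger})\exp(\iota_{\pi_Y})\,\theta,
\]
where all components of $\theta$ have $p-q\in\{0,2,\dots\}$.

For the pairing $\int_X\alpha\wedge\beta$, multiplication by a $(0,2)$-form and contraction with a bivector are self-adjoint. Contraction with an element of $\Omega^{0,1}(T)$ is an even derivation, hence skew-adjoint. So the adjoint of $\iota_{\pi_X^\dagger}$ is $-\iota_{\pi_X}$.

Let $\exp(\iota_{\pi_X})\alpha$ be a closed form representing a class in $F^k_{\pi_X}$, where all components of $\alpha$ have $p-q\in\{k,k+2,\dots\}$. Its image under $\Phi$ is represented by
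\[
\exp(\iota_{\pi_Y})\int_X\theta\wedge\alpha .
\]
Integration over $X$ preserves $p-q$, so this class lies in $F^k_{\pi_Y}$.

Suppose that $\Phi$ is an isomorphism of the undeformed filtered spaces. Then the inclusions are equalities, by Lemma \ref{lem:degen} and Nakayama's lemma. If $Y$ has trivial canonical bundle, Lemma \ref{lem:torelli} shows that they determine the gauge class of $\pi_Y$, and hence $\cA_Y$.
\end{proof}

\end{document}
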